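\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\fh}{f_{\rm hom}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

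\title[Quantitative nonconvex homogenization]{Quantitative homogenization of nonconvex quasi-crystalline, periodic, and random functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homogenization error for functionals
\[
u\in L^p(\Omega;\R^d)\mapsto\int_\Omega f\Big(\frac x\e,u(x)\Big)\,dx,\qquad \cA u=0,
\]
where $\cA$ has constant rank and $f$ is coercive but has no convexity property. The medium may be a Diophantine cut-and-project quasicrystal, periodic, of Penrose type, or random with finite range of dependence. We prove that, for every mean field, the cell energies on cubes of side $L$ converge at the rate $(\log L)^{-\alpha}$ for all $\alpha<1/(4+\max\{p,2\})$, and we obtain the corresponding estimate for Dirichlet problems. The logarithm cannot be avoided: we construct a periodic polyconvex energy on $3\times3$ matrices for which the error in the Braides--M\"uller formula is at least $c(\log L)^{-6}$. As applications, we estimate the error made by replacing a quasicrystal with a periodic approximant, and we prove the local character of the $G$-closure without convexity.
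\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A homogenization theorem replaces a finely mixed material with a uniform one. To use it, one has to know how large a sample must be before it behaves like the uniform material. This is well understood for linear and for uniformly convex models. The nonconvex models of finite elasticity and of phase transformations are harder, because the material can create its own microstructure at every scale above that of the heterogeneities. Even for a periodic medium, the effective energy of Braides \cite{Br85} and M\"uller \cite{Mu87} is a limit of minimum problems on $L^n$ cells as $L\to\infty$. One cell does not suffice \cite{Mu87}, not even after quasiconvexification \cite{BaGl10}.

The question is especially natural for quasicrystals, which have no periodicity cell in physical space. In the cut-and-project description, their coefficients are the restriction of a periodic function to an irrational subspace of a larger space. Building on \cite{BoGuZo10}, Ferreira, Fonseca, and Venkatraman \cite{FFV21} used this description to obtain a tractable formula for the effective energy of convex functionals under differential constraints. They left the nonconvex case open \cite[Remark~1.2]{FFV21}. The existence of a homogenized limit without convexity is known in great generality; see \cite{Br85,MeMi94,BrRiSo09} for gradients and \cite{BrFoLe00,DMFeFo25} for general constraints. These results give no error bound for a sample of finite size. In this paper, we provide such a bound and show that its logarithmic form cannot be improved.

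Let $1<p<\infty$, and let $\cA$ be a homogeneous linear differential operator with constant coefficients, acting on fields $u:\R^n\to\R^d$. We assume that its symbol $\mathbb A(k)$ has the same rank for all $k\in\R^n\setminus\{0\}$. We write $\jb\xi:=(1+|\xi|^2)^{1/2}$ and $Q:=(0,1)^n$. Our hypotheses on the Borel function $f:\R^n\times\R^d\to[0,\infty)$ involve a constant $\Lambda\ge1$.
\begin{enumerate}
\item[(H1)] (Growth.) For all $x$ and $\xi$, we have $\Lambda^{-1}|\xi|^p-\Lambda\le f(x,\xi)\le\Lambda\jb\xi^p$.
\item[(H2)] (Continuity.) For all $x$, $\xi$, and $\eta$, we have $|f(x,\xi)-f(x,\eta)|\le\Lambda(\jb\xi+\jb\eta)^{p-1}|\xi-\eta|$.
\item[(H3)] (Structure.) One of the following conditions holds.
\begin{enumerate}
\item[(a)] \emph{Cut-and-project media.} We have $f(x,\xi)=\mathsf f(Rx,\xi)$, where $R\in\R^{\bar n\times n}$ and $\mathsf f$ satisfies (H1)--(H2) and is $\Z^{\bar n}$-periodic in its first variable. Moreover, for some $\vartheta\in(0,1]$ and $\tau>0$,
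\[
|\mathsf f(y,\xi)-\mathsf f(y',\xi)|\le\Lambda|y-y'|^\vartheta\jb\xi^p,\qquad |R^*k|\ge\Lambda^{-1}|k|^{-\tau}\ \text{ for } k\in\Z^{\bar n}\setminus\{0\}.
\]
\item[(b)] \emph{Linearly repetitive media.} For all $s\ge1$ and $x,x'\in\R^n$, there is $z$ with $|z-x'|\le\Lambda s$ such that $f(z+y,\cdot)=f(x+y,\cdot)$ for a.e.\ $y\in sQ$.
\item[(c)] \emph{Random media.} The integrand is a jointly measurable random field whose realizations satisfy (H1)--(H2). Its law is invariant under $\Z^n$-translations, and its restrictions to sets at distance greater than $\Lambda$ are independent.
\end{enumerate}
\end{enumerate}

For an open set $\Omega$, let $\cD(\Omega)$ be the space of fields $v\in L^p(\R^n;\R^d)$ with compact support in $\Omega$, zero integral, and $\cA v=0$. If $\cA={\rm curl}$ and $\Omega$ is bounded and convex, these are the gradients of the $W^{1,p}$ maps with compact support in $\Omega$. For a cube $P$, the Dirichlet \emph{cell energy} is
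\[
f_P(\xi):=\inf_{v\in\cD(P)}\fint_Pf(x,\xi+v(x))\,dx .
\]
The periodic cell energy $f^\#_P(\xi)\le f_P(\xi)$ is the same infimum taken over all $P$-periodic, $\cA$-free fields $v\in L^p_{\rm loc}$ with zero mean. Throughout the paper, we fix
\[
q:=\max\{p,2\},\qquad 0<\alpha<\frac1{q+4}.
\]

\begin{theorem}\label{thm:main}
Assume (H1)--(H3). There is a deterministic $\cA$-quasiconvex function $\fh$ such that, for every $\xi\in\R^d$ and every cube $P$ of side $L\ge2$,
\begin{equation}\label{eq:main}
|f_P(\xi)-\fh(\xi)|+|f_P^\#(\xi)-\fh(\xi)|\le\frac{C\jb\xi^p}{(\log L)^\alpha}.
\end{equation}
In case (c), this holds with probability at least $1-Ce^{-(\log L)^2}$. The constant $C$ depends only on $\cA$, $p$, $\Lambda$, $\alpha$ and, in case (a), on $\bar n$, $\vartheta$, $\tau$.
\end{theorem}

\begin{remark}[On the hypotheses of Theorem~\ref{thm:main}]
(i) By Liouville's inequality, the Diophantine condition in (a) holds whenever $R$ has algebraic entries and $R^*k\ne0$ for all integer $k\ne0$. This includes the icosahedral matrix in \cite{FFV21}. (ii) Condition (b) requires no continuity in $x$. It covers all periodic media, as well as the composites built on a Penrose tiling \cite{So98,LaPl03}. (iii) Unlike \cite{FFV21}, we assume coercivity. We assume neither convexity, nor differentiability in $\xi$, nor smallness of $\xi$.
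\end{remark}

Algebraic rates are known for linear quasiperiodic equations and for uniformly convex or monotone problems in random media; see \cite{AGK16,ArSm16,FiNe21} and the references therein. For nonconvex vectorial integrals, Neukamm and Sch\"affner \cite{NeSc18} proved error estimates for periodic elastic composites under small loads, and \cite{NeScVa21} treats random laminates near the rotations. Both works reduce the problem to a convex one. To our knowledge, Theorem~\ref{thm:main} gives the first rate valid at all strains, even for periodic media and $\cA={\rm curl}$. Our second result shows that the algebraic rates do not persist in this generality.

\begin{theorem}\label{thm:lower}
Let $n=3$, $p=2$, and $\cA={\rm curl}$ on $\R^{3\times3}$. There is a $Q$-periodic integrand $f$ satisfying (H1)--(H2), smooth in $x$, and polyconvex and $C^{1,1}$ in $\xi$, such that, for some $c>0$,
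\[
f_{LQ}(0)-\fh(0)\ge f^\#_{LQ}(0)-\fh(0)\ge\frac c{(\log L)^6}\qquad\text{for all integers }L\ge2.
\]
The same bound holds for the quasiperiodic integrand $(2+\cos(2\pi\sqrt2\,x_1))f(x,\xi)$, which satisfies (a).
\end{theorem}

Thus, the worst-case error in nonconvex homogenization lies between two negative powers of $\log L$. We do not determine the best power.

Next, we turn to boundary value problems. Given a bounded, convex, open set $\Omega$, let
\[
F_\e(u):=\int_\Omega f\Big(\frac x\e,u\Big)dx,\qquad F_{\rm hom}(u):=\int_\Omega\fh(u)\,dx .
\]
We denote by $\|\cdot\|_*$ the norm dual to that of $W^{1,p'}(\Omega;\R^d)$; it metrizes weak convergence on bounded subsets of $L^p$. The following theorem quantifies the $\Gamma$-convergence of $F_\e$ to $F_{\rm hom}$.

\begin{theorem}\label{thm:dirichlet}
Assume (H1)--(H3), and let $u_0:\Omega\to\R^d$ be Lipschitz, $\rho\ge1$, and $0<\e\le\frac12$. For every $v\in\cD(\Omega)$ with $\|v\|_{L^p}\le\rho$, there are $v^\pm\in\cD(\Omega)$ with $\|v^\pm\|_{L^p}\le C$ and $\|v^\pm-v\|_*\le C|\log\e|^{-\alpha}$ such that
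\[
F_{\rm hom}(u_0+v^-)\le F_\e(u_0+v)+\frac{C}{|\log\e|^{\alpha}},\qquad
F_\e(u_0+v^+)\le F_{\rm hom}(u_0+v)+\frac{C}{|\log\e|^{\alpha}}.
\]
Here, $C$ also depends on $\Omega$, $u_0$, and $\rho$. In case (c), this holds for all $v$ simultaneously with probability at least $1-Ce^{-(\log\e)^2}$.
\end{theorem}

By coercivity, it follows that for each load $h\in W^{1,p'}(\Omega;\R^d)$, the infima of $F_\e(u)-\int_\Omega h\cdot u$ and $F_{\rm hom}(u)-\int_\Omega h\cdot u$ over $u_0+\cD(\Omega)$ differ by $O(|\log\e|^{-\alpha})$.

Our last two results concern approximation by periodic media. In computations, a quasicrystal is often replaced with a crystal by making $R$ rational. The two media are not uniformly close, but their effective energies are.

\begin{theorem}\label{thm:approx}
Assume (H1), (H2), and (a). Let $R'$ be a rational matrix with $0<|R-R'|\le\frac12$, and set $f'(x,\xi):=\mathsf f(R'x,\xi)$. Then, with $C$ independent of $R'$,
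\[
|f'_{\rm hom}(\xi)-\fh(\xi)|\le C\jb\xi^p\,\big|\log|R-R'|\big|^{-\alpha}\qquad\text{for all }\xi\in\R^d .
\]
\end{theorem}

\begin{theorem}\label{thm:closure}
Let $\cA={\rm curl}$, and let the integrands $f^k$, $k\in\N$, satisfy (H1)--(H2) with the same $\Lambda$. Assume that, for every open $U\subset\Omega$, the functionals $\int_Uf^k(x,\nabla\varphi)\,dx$ on $W^{1,p}$ $\Gamma$-converge in $L^p$ to $\int_Uf^\infty(x,\nabla\varphi)\,dx$, where $f^\infty$ is a Carath\'eodory function. Let $f^{k,x,\rho}$ be the periodic extension of the restriction of $f^k$ to $x+\rho Q$. Then, for a.e.\ $x\in\Omega$ and all $\xi$,
\[
f^\infty(x,\xi)=\lim_{\rho\to0^+}\lim_{k\to\infty}(f^{k,x,\rho})_{\rm hom}(\xi).
\]
\end{theorem}

If the $f^k$ are mixtures of finitely many phases with weakly convergent characteristic functions, Theorem~\ref{thm:closure} says that the effective density at a.e.\ point is a limit of effective densities of periodic mixtures, whose volume fractions converge to the local ones. This local character of the $G$-closure is known for linear and monotone equations (see \cite{Ra01}). Babadjian and Barchiesi \cite{BaBa09} proved it for convex energies and obtained only a weaker statement without convexity.

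We prove Theorems~\ref{thm:main}, \ref{thm:dirichlet}, and \ref{thm:approx} in Section~\ref{sec:hom}, and Theorems~\ref{thm:lower} and \ref{thm:closure} in Section~\ref{sec:curl}. As in \cite{DMMo86,ArSm16}, we follow the decreasing sequence $g_j$ of mean cell energies at scale $2^j$. Where this sequence decreases slowly, it almost satisfies Jensen's inequality for fields with a limited range of frequencies. A competitor may, however, use many such ranges, and the errors would add up. The key step, Lemma~\ref{lem:stable}, removes this accumulation: a function that almost satisfies these inequalities is close to one that satisfies them exactly, uniformly in the range of frequencies. Its proof superposes independent translates of a test field to amplify small violations of the inequality. It also uses mollification as in Krylov's error estimates for Bellman equations \cite{Kr97}. The frequency ranges are separated by a square-function argument familiar from quantitative differentiation \cite{Do85}.

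\section{Notation and Preliminaries}

All cubes and boxes have sides parallel to the axes. We write $L^p_\#$ for the $Q$-periodic fields in $L^p_{\rm loc}$, and $\|\cdot\|_p$ for the norm of $L^p(Q)$. The \emph{spectrum} of $u\in L^p_\#$ is the set of $k\in\Z^n$ with $\hat u(k)\ne0$. We denote by $\phi_r$ a standard mollifier supported in the ball of radius $r$. The positive constants $c$ and $C$ may change from line to line and have the dependence stated in Theorem~\ref{thm:main}. We set $\sigma:=1/(2p)$ and $\beta:=\frac12(1-(q+4)\alpha)>0$. With each $t\in\N$, we associate the integers
\begin{equation}\label{eq:param}
m:=\lceil t^\beta\rceil,\qquad I:=\lceil t^{q\alpha}\rceil,\qquad K:=\lceil t^{4\alpha}\rceil .
\end{equation}
Then $I^{-1/q}\le t^{-\alpha}$, $KIm=o(t)$, and $2^{-cm}$ decays faster than every power of $t$. By ``$t$ large'' we mean $t\ge C$; in particular, we then have $m,I\ge2$ and $9KIm\le t$.

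\subsection{Integrands and cell energies}

An integrand, possibly independent of $x$, is \emph{admissible} if it is nonnegative and satisfies (H1)--(H2) with $C$ in place of $\Lambda$. If $F$ satisfies (H2), then H\"older's inequality gives, on any probability space,
\begin{equation}\label{eq:pert}
\int|F(\cdot,u)-F(\cdot,u')|\le C\big(1+\|u\|_{L^p}+\|u'\|_{L^p}\big)^{p-1}\|u-u'\|_{L^p}.
\end{equation}
We use this estimate whenever we replace a field with a nearby one.

Let $F$ be admissible. By (H1), only competitors with $\fint_P|v|^p\le C\jb\xi^p$ matter in the definitions of $F_P(\xi)$ and $F_P^\#(\xi)$. Together with \eqref{eq:pert} and Jensen's inequality, this shows that $F_P$ and $F_P^\#$ are admissible. It also shows that if $F'$ is admissible and $|F-F'|\le\delta\jb\cdot^p$ on $P$, then $|F_P-F'_P|\le C\delta\jb\cdot^p$. By separability, the infima may be taken over countable sets, so cell energies are measurable in all parameters.

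Competitors on disjoint cubes can be added. Hence, if $P$ is divided into congruent cubes, then $F_P$ is at most the average of their cell energies. Similarly, if $P$ has side $L\ge\ell$, we may use the cubes of a grid of mesh $\ell$ that lie in $P$, and average over the position of the grid, to get
\begin{equation}\label{eq:subadd}
F_P(\xi)\le\fint_PF_{z+\ell Q}(\xi)\,dz+C\frac\ell L\jb\xi^p .
\end{equation}

\subsection{Frequency decomposition of $\cA$-free fields}

Fix a radial $\psi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1/2}$. For $j\ge0$, let $\Pi_j$ be the Fourier multiplier on $L^p_\#$ with symbol $\psi(2^{-j}k)$. For a finite set $J$ of positive integers, let $\Delta_J:=\sum_{j\in J}(\Pi_j-\Pi_{j-1})$. These operators preserve $\cA$-free fields. We have the standard estimates
\begin{equation}\label{eq:BJ}
\|\Pi_ju\|_p\le C\|u\|_p,\qquad\|u-\Pi_ju\|_p\le C2^{-j}\|\nabla u\|_p,\qquad\|\nabla u\|_p\le C\lambda\|u\|_p,
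\end{equation}
the last one for $u$ with spectrum in $\{|k|\le\lambda\}$. We denote by $\cV_j$ the vector space of real, $\cA$-free trigonometric polynomials with spectrum in $\{0<|k|\le2^j\}$.

\begin{lemma}\label{lem:gap}
We have $\|\Delta_Ju\|_p\le C\|u\|_p$ for all $J$. If $J_1,\dots,J_I$ are disjoint, then
$\min_a\|\Delta_{J_a}u\|_p\le CI^{-1/q}\|u\|_p$.
\end{lemma}

\begin{proof}
By the Mikhlin theorem on the torus (see \cite{Gr14}), $\|\sum_a\pm\Delta_{J_a}u\|_p\le C\|u\|_p$ for all choices of signs. By Khintchine's inequality, $(\sum_a|\Delta_{J_a}u|^2)^{1/2}$ has $L^p$ norm at most $C\|u\|_p$. This norm dominates $(\sum_a\|\Delta_{J_a}u\|_p^q)^{1/q}$, because $\ell^2\subset\ell^p$ if $p\ge2$, and by Minkowski's inequality if $p\le2$.
\end{proof}

The next lemma turns a rapidly oscillating field into Dirichlet competitors on small cubes.

\begin{lemma}\label{lem:cut}
Let $\ell>0$ and $S\ge1$, and let $u\in L^p_\#$ be $\cA$-free with spectrum in $\{|k|\ge S/\ell\}$. There are fields $w_z\in\cD(Q)$, $z\in Q$, such that, with norms taken in $(z,y)$,
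\[
\|w_z(y)-u(z+\ell y)\|_{L^p(Q\times Q)}\le CS^{-\sigma}\|u\|_p .
\]
If $\nabla u\in L^p_\#$, then also $\|\nabla_yw_z(y)\|_{L^p(Q\times Q)}\le C(\ell\|\nabla u\|_p+S\|u\|_p)$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1]{Rai19}, there is a homogeneous operator $\cB$ with constant coefficients whose symbol satisfies $\operatorname{im}\mathbb B(k)=\ker\mathbb A(k)$ for all $k\ne0$. Composing with the Laplacian if necessary, we assume that it has order $\kappa\ge1$. Since $\mathbb B$ has constant rank, its Moore--Penrose inverse $\mathbb B^\dagger$ is smooth and $(-\kappa)$-homogeneous away from $0$. Define $\varphi$, with zero mean, by $\hat\varphi(k):=(2\pi{\rm i})^{-\kappa}\mathbb B^\dagger(k)\hat u(k)$. Then $\cB\varphi=u$. Inserting the factor $1-\psi(\ell k/S)$, which equals $1$ on the spectrum, and using Mikhlin's theorem, we obtain
\[
\|\nabla^{\kappa-i}\varphi\|_p\le C(\ell/S)^i\|u\|_p,\qquad 0\le i\le\kappa .
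\]
Take $\chi\in C_c^\infty(Q;[0,1])$ with $|Q\cap\{\chi\ne1\}|\le CS^{-1/2}$ and $|\nabla^i\chi|\le CS^{i/2}$ for $i\le\kappa+1$. Set
\[
w_z(y):=\cB\big[\chi\big(\tfrac{\cdot-z}\ell\big)\varphi\big](z+\ell y).
\]
Then $w_z\in\cD(Q)$. By the Leibniz rule, $w_z(y)-\chi(y)u(z+\ell y)$ is a sum of terms of the form $\ell^{-i}\nabla^i\chi(y)\nabla^{\kappa-i}\varphi(z+\ell y)$ with $1\le i\le\kappa$. Integrating in $z$ first, we see that each has norm at most $CS^{-i/2}\|u\|_p$, and that $(1-\chi(y))u(z+\ell y)$ has norm at most $CS^{-\sigma}\|u\|_p$. This proves the first estimate. The second follows by differentiating the same expansion in $y$.
\end{proof}

\subsection{Averages of cell energies}

In the proof of Theorem~\ref{thm:main}, hypothesis (H3) is used only through the following lemma. The argument in case (b) is that of Lagarias and Pleasants \cite{LaPl03}.

\begin{lemma}\label{lem:avg}
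Assume (H1)--(H3). There are $\gamma>0$ and deterministic admissible functions $g_0\ge g_1\ge\cdots$ on $\R^d$ such that, for all $j\ge0$, $S\ge1$, $\xi\in\R^d$, and every cube $P$ of side $2^jS$,
\begin{equation}\label{eq:avg}
\Big|\fint_Pf_{z+2^jQ}(\xi)\,dz-g_j(\xi)\Big|\le CS^{-\gamma}\jb\xi^p .
\end{equation}
In case (c), this holds with probability at least $1-C\exp(-S^\gamma)$.
\end{lemma}

\begin{proof}
Fix $j$ and $\xi$, and set $Y(z):=\jb\xi^{-p}f_{z+2^jQ}(\xi)\in[0,\Lambda]$.

In case (a), $Y(z)=\mathsf Y(Rz)$, where $\mathsf Y(y)$ is the normalized cell energy of $\mathsf f(y+R\,\cdot,\cdot)$ on $2^jQ$. This function is periodic, and its $C^{0,\vartheta}$ norm is bounded independently of $j$. For $D\ge1$, it is uniformly within $CD^{-\vartheta}$ of a trigonometric polynomial of degree at most $D$ with bounded coefficients. For $0<|k|\le D$, the average of $e^{2\pi{\rm i}k\cdot Rz}$ over $P$ is at most $CD^\tau/S$ in modulus. Hence, $|\fint_PY-\int_{(0,1)^{\bar n}}\mathsf Y|\le C(D^{-\vartheta}+D^{\bar n+\tau}/S)$, and we take $D$ to be a small power of $S$.

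In case (b), for $s\ge2^j$, let $a^+(s)$ and $a^-(s)$ be the supremum and the infimum of the averages of $Y$ over boxes with all sides at least $s$. By subdivision, it suffices to consider sides in $[s,2s]$. On such a box $B$, the function $Y$ is determined by the restriction of $f$ to a cube of side $3s$. Let $\lambda:=6\Lambda+6$. By (b), every box $B'$ with sides in $[\lambda s,2\lambda s]$ contains a translate of $B$ that has the same average of $Y$ and lies at distance at least $s$ from $\partial B'$. Extending the faces of this translate divides $B'$ into $3^n$ boxes with sides at least $s$. Therefore,
\[
a^+(\lambda s)\le a^+(s)-(2\lambda)^{-n}\big(a^+(s)-a^-(s)\big),\qquad a^-(\lambda s)\ge a^-(s).
\]
By iteration, the nested intervals $[a^-(2^jS),a^+(2^jS)]$ have length at most $CS^{-\gamma}$. We define $\jb\xi^{-p}g_j(\xi)$ to be their common point.

In case (c), we divide $P$ into $\lfloor S\rfloor^n$ cubes of side $2^j$ and a remainder of relative volume at most $n/S$. The averages of $Y$ over these cubes have the common expectation $\mathbb E\int_QY$, and they can be split into $C$ families of independent variables. Hoeffding's inequality gives \eqref{eq:avg} with $\gamma=1/4$.

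In all three cases,
\begin{equation}\label{eq:gj}
g_j(\xi)=\lim_{L\to\infty}\mathbb E\fint_{LQ}f_{z+2^jQ}(\xi)\,dz,
\end{equation}
where the expectation is omitted in cases (a) and (b). Hence, $g_j$ is admissible. Dividing a cube into $2^n$ equal cubes gives $g_{j+1}\le g_j$.
\end{proof}

\section{Approximate $\cA$-quasiconvexity}\label{sec:stable}

The results in this section do not involve the medium. We first show that an approximate Jensen inequality on $\cV_M$ can be made exact. It is essential that the constants do not depend on $M$.

\begin{lemma}\label{lem:stable}
Let $G:\R^d\to\R$ be admissible, $M\in\N$, and $0<\delta\le1$. Assume that
\begin{equation}\label{eq:almost}
G(\xi)\le\int_QG(\xi+v)\,dx+\delta\big(\jb\xi^p+\|v\|_p^p\big)\qquad\text{for all }\xi\in\R^d,\ v\in\cV_M .
\end{equation}
Then there is a function $H$, satisfying (H2) with constant $C$, such that $|H-G|\le C\delta^{1/5}\jb\cdot^p$ and
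\begin{equation}\label{eq:exact}
H(\xi)\le\int_QH(\xi+v)\,dx\qquad\text{for all }\xi\in\R^d,\ v\in\cV_M .
\end{equation}
\end{lemma}

\begin{proof}
Set $r:=\delta^{1/5}$ and $G_\rho:=G*\phi_{r\rho}$ for $\rho\ge1$. Given $v\in\cV_M\setminus\{0\}$, define
\[
\cT F(\xi):=\int_QF(\xi+v)\,dx,\qquad\cL:=\cT-{\rm Id},\qquad s:=\int_Q|v|^2\jb v^{p-2}\,dx .
\]

\textit{Step~1.} We show that
\begin{equation}\label{eq:quad}
\cL G_\rho(\xi)\ge-Cr\int_Q|v|^2(\rho+|v|)^{p-2}\,dx\qquad\text{if }|\xi|\le2\rho .
\end{equation}
The function $\rho^{-p}G(\rho\,\cdot)$ satisfies (H1), (H2), and \eqref{eq:almost} with the same constants as $G$, and $v/\rho\in\cV_M$. We may therefore assume that $\rho=1$.

If $|F|+|DF|+|D^2F|\le B\jb\cdot^p$, then
\begin{equation}\label{eq:L}
|\cL F|\le CBs\jb\cdot^p .
\end{equation}
Indeed, since $v$ has zero mean, $\cL F(\xi)$ is the integral of $F(\xi+v)-F(\xi)-DF(\xi)v$. We use Taylor's formula where $|v|\le1$ and estimate the three terms separately where $|v|>1$. The derivatives of $G_1$ of order at most four are bounded by $Cr^{-3}\jb\cdot^p$, the operator $\cL$ commutes with derivatives, and $\cT$ preserves order. Hence, \eqref{eq:L} yields
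\begin{equation}\label{eq:L2}
|\cL^2G_1|\le Cr^{-3}s^2\jb\cdot^p,\qquad\cT^k\jb\cdot^p\le(1+Cs)^k\jb\cdot^p\quad\text{for }k\in\N .
\end{equation}

Next, by periodicity,
\[
\cT^kF(\xi)=\int_{Q^k}\int_QF\Big(\xi+\sum_{i=1}^kv(x+x_i)\Big)\,dx\,dx_1\cdots dx_k .
\]
For fixed $x_1,\dots,x_k$, the field $\sum_iv(\cdot+x_i)$ belongs to $\cV_M$. We apply \eqref{eq:almost} to it, integrate in $x_1,\dots,x_k$, use \eqref{eq:L2}, and mollify. This gives
\[
\cT^kG_1-G_1\ge-C\delta(1+Cs)^k\jb\cdot^p .
\]
From the identity $\cT^k-{\rm Id}=k\cL+\sum_{i=0}^{k-2}(k-1-i)\cT^i\cL^2$ and \eqref{eq:L2}, we deduce that
\[
\cL G_1(\xi)\ge-C(1+Cs)^k\Big(\frac{r^5}k+\frac{(k-1)s^2}{r^3}\Big)\qquad\text{for }|\xi|\le2 .
\]
Choose $k:=\lceil r^4/s\rceil$. If $s\le r^4$, then $r^4\le ks\le2r^4$, and the right-hand side is at least $-Crs$. If $s>r^4$, then $k=1$, and it is at least $-C(1+s)r^5\ge-Crs$. This proves \eqref{eq:quad}.

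\textit{Step~2.} For constants $a$ and $b$ to be chosen, define
\[
H_\rho(\xi):=G_\rho(\xi)+ar\big(p\rho^{p-1}\jb\xi-(p-1)\rho^p\big)+br\jb\xi^p,\qquad H:=\sup_{\rho\ge1}H_\rho .
\]
By (H2), $|G_\rho(\xi)-G(\xi)|\le Cr(\jb\xi^p+\rho^p)$. The expression multiplying $ar$ equals $\jb\xi^p$ when $\rho=\jb\xi$, and it is at most $\jb\xi^p-c(\jb\xi^p+\rho^p)$ when $\rho/\jb\xi\notin[\frac12,2]$. Thus, for a large constant $a$, the supremum is attained at some $\rho=\rho(\xi)\in[\frac12\jb\xi,2\jb\xi]$.

The function $\jb\cdot$ is convex. Moreover, $D^2\jb\cdot^p\ge c\jb\cdot^{p-2}{\rm Id}$, so Taylor's formula gives
\[
\cL\jb\cdot^p(\xi)\ge c\int_Q|v|^2(\jb\xi+|v|)^{p-2}\,dx .
\]
In view of \eqref{eq:quad}, we can fix the constant $b$ so that $\cL H_\rho(\xi)\ge0$ for $\rho=\rho(\xi)$ and all $v\in\cV_M$. For this $\rho$,
\[
\cT H(\xi)\ge\cT H_\rho(\xi)\ge H_\rho(\xi)=H(\xi),
\]
which is \eqref{eq:exact}. Since $\rho\le2\jb\xi$, we also have $|H(\xi)-G(\xi)|\le Cr\jb\xi^p$ and
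\[
H(\xi)-H(\eta)\le H_\rho(\xi)-H_\rho(\eta)\le C(\jb\xi+\jb\eta)^{p-1}|\xi-\eta| .\qedhere
\]
\end{proof}

The exact inequality can now be iterated over many ranges of frequencies. We recall \eqref{eq:param}.

\begin{lemma}\label{lem:windows}
Let $t$ be large and $M:=3Im$. If $H$ satisfies \eqref{eq:exact} and (H2) with constant $C$, then
\[
H(\xi)\le\int_QH(\xi+v)\,dx+Ct^{-\alpha}\big(\jb\xi^p+\|v\|_p^p\big)\qquad\text{for all }\xi\in\R^d,\ v\in\cV_{5t}.
\]
\end{lemma}

\begin{proof}
We have $v=\Delta_{\{1,\dots,5t+1\}}v$. Divide the positive integers into consecutive groups of $3m$ elements, and color the groups cyclically with $I$ colors. By Lemma~\ref{lem:gap}, the part of $v$ corresponding to one of the colors has norm at most $Ct^{-\alpha}\|v\|_p$. The remaining indices form intervals $(b_i,c_i]$, $i\ge1$, with $c_i-b_i\le M-3m$ and $b_{i+1}=c_i+3m$. Set
\[
v_i:=(\Pi_{c_i}-\Pi_{b_i})v,\qquad u_0:=\xi,\qquad u_i:=u_{i-1}+v_i .
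\]
By Lemma~\ref{lem:gap}, $\|u_i-\xi\|_p\le C\|v\|_p$ for all $i$, and $\|u_{5t+1}-\xi-v\|_p\le Ct^{-\alpha}\|v\|_p$. Since $t2^{-\sigma m}\le Ct^{-\alpha}$, it suffices to prove that
\begin{equation}\label{eq:onestep}
\int_QH(u_{i-1})\,dx\le\int_QH(u_i)\,dx+C2^{-\sigma m}\big(\jb\xi^p+\|v\|_p^p\big).
\end{equation}

The spectrum of $v_i$ lies in $\{2^{b_i-1}\le|k|\le2^{c_i}\}$. Let $w_z$ be given by Lemma~\ref{lem:cut} for $v_i$, with $S=2^m$ and $\ell=2^{m+1-b_i}$. By \eqref{eq:BJ}, the norm of $\nabla_yw_z$ in $L^p(Q\times Q)$ is at most $C2^{M-2m}\|v\|_p$. Extending $w_z$ periodically, we find that $\Pi_Mw_z\in\cV_M$ and that $w_z-\Pi_Mw_z$ has norm at most $C2^{-2m}\|v\|_p$. Furthermore, the spectrum of $u_{i-1}$ lies in $\{|k|\le2^{b_i-3m}\}$, so $\ell\|\nabla u_{i-1}\|_p\le C2^{-2m}\|v\|_p$. Altogether,
\[
\|u_i(z+\ell y)-u_{i-1}(z)-\Pi_Mw_z(y)\|_{L^p(Q\times Q)}\le C2^{-\sigma m}\|v\|_p .
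\]
By \eqref{eq:exact}, $H(u_{i-1}(z))\le\int_QH(u_{i-1}(z)+\Pi_Mw_z(y))\,dy$. Integrating in $z$, and using \eqref{eq:pert} and the periodicity of $u_i$, we obtain \eqref{eq:onestep}.
\end{proof}

The two lemmas give a rate for any decreasing sequence with the following two properties.

\begin{proposition}\label{prop:abstract}
Let $g_0\ge g_1\ge\cdots$ be admissible functions on $\R^d$ with limit $g_\infty$. Assume that, for every $\xi\in\R^d$:
\begin{enumerate}
\item[(i)] for all $j\ge0$, $M\ge1$, and $v\in\cV_M$,
\[
g_{j+3M}(\xi)\le\int_Qg_j(\xi+v)\,dx+C2^{-\sigma M}\big(\jb\xi^p+\|v\|_p^p\big);
\]
\item[(ii)] for every large $t$, there is $v\in\cV_{5t}$ with $\|v\|_p\le C\jb\xi$ and
\[
\int_Qg_t(\xi+v)\,dx\le g_{4t}(\xi)+Ct^{-\alpha}\jb\xi^p .
\]
\end{enumerate}
Then $g_\infty$ is $\cA$-quasiconvex, and $0\le g_t-g_\infty\le Ct^{-\alpha}\jb\cdot^p$ for all $t\ge1$.
\end{proposition}

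\begin{proof}
Letting $j\to\infty$ and then $M\to\infty$ in (i), we get $g_\infty(\xi)\le\int_Qg_\infty(\xi+v)\,dx$ for all $v\in\bigcup_M\cV_M$. By density, this holds for every $\cA$-free $v\in L^p_\#$ with zero mean; that is, $g_\infty$ is $\cA$-quasiconvex in the sense of \cite{FoMu99}.

Set $\omega(t):=\sup_\xi\jb\xi^{-p}(g_t(\xi)-g_{2t}(\xi))\le C$. For large $t$, let $M:=3Im$ and
\[
G:=\frac1K\sum_{i=0}^{K-1}g_{t+3iM}.
\]
Since $3KM\le t$, we have $g_{2t}\le G\le g_t$. We average (i) over $j=t+3iM$, $0\le i<K$. The average of the left-hand sides is $G-K^{-1}(g_t-g_{t+3KM})$. Hence, $G$ satisfies \eqref{eq:almost} with
\[
\delta:=\frac{\omega(t)}K+C2^{-\sigma M}\le1 .
\]
Let $H$ be given by Lemma~\ref{lem:stable}, and let $v$ be given by (ii). Applying Lemma~\ref{lem:windows} to $H$ and using $|H-G|\le C\delta^{1/5}\jb\cdot^p$, we obtain
\[
g_{2t}(\xi)\le G(\xi)\le\int_QG(\xi+v)\,dx+C(\delta^{1/5}+t^{-\alpha})\jb\xi^p\le g_{4t}(\xi)+C(\delta^{1/5}+t^{-\alpha})\jb\xi^p .
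\]
Thus, $\omega(2t)\le C(t^{-4\alpha}\omega(t))^{1/5}+Ct^{-\alpha}$. In terms of $a(t):=t^\alpha\omega(t)$, this reads
\[
a(2t)\le Ca(t)^{1/5}+C .
\]
It follows that $a(2^i)\le C$ for all $i\ge0$. Summing $\omega(2^i)\le C2^{-i\alpha}$ proves the claim when $t$ is a power of two, and monotonicity gives the general case.
\end{proof}

\section{Quantitative homogenization}\label{sec:hom}

In this section, we assume (H1)--(H3), we let $g_j$ be the functions in Lemma~\ref{lem:avg}, and we define $\fh:=\lim_jg_j$. We verify the hypotheses of Proposition~\ref{prop:abstract} and then deduce Theorems~\ref{thm:main}, \ref{thm:dirichlet}, and \ref{thm:approx}.

\begin{lemma}\label{lem:upper}
The sequence $(g_j)$ satisfies condition (i) of Proposition~\ref{prop:abstract}.
\end{lemma}

\begin{proof}
Let $v\in\cV_M$. By Lemma~\ref{lem:cut} with $\ell=S=2^M$ and Chebyshev's inequality, there are $z\in Q$ and $w\in\cD(Q)$ such that
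\[
\|w-v(z+2^M\cdot)\|_p\le C2^{-\sigma M}\|v\|_p,\qquad\|\nabla w\|_p\le C4^M\|v\|_p .
\]
Divide $Q$ into the cubes $8^{-M}(e+Q)$, $e\in\{0,\dots,8^M-1\}^n$. Let $\bar w$ be the function equal on each of them to the mean $w_e$ of $w$. By Poincar\'e's inequality, $\|w-\bar w\|_p\le C2^{-M}\|v\|_p$. Given $x\in\R^n$, we rescale $w$ to the cube $x+2^{j+3M}Q$, and on each subcube $x+2^j(e+Q)$ we add an almost optimal competitor for the mean field $\xi+w_e$. By \eqref{eq:pert},
\[
f_{x+2^{j+3M}Q}(\xi)\le8^{-Mn}\sum_ef_{x+2^j(e+Q)}(\xi+w_e)+C2^{-M}\big(\jb\xi^p+\|v\|_p^p\big).
\]
By \eqref{eq:gj}, $g_{j+3M}(\xi)$ is at most $\int_Qg_j(\xi+\bar w)\,dx$ plus the same error. To conclude, we replace $\bar w$ with $v(z+2^M\cdot)$, which has the same distribution as $v$.
\end{proof}

For lower bounds, we look for a range of scales on which a given field hardly oscillates.

\begin{lemma}\label{lem:coarse}
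Let $t$ be large, let $N_0\ge0$ be an integer, and let $u\in L^p_\#$ be $\cA$-free. There is an integer $b\in[N_0+3m,N_0+t]$ with the following properties. Set $u':=\Pi_{b-3m}u$, and let $\bar u$ equal the mean of $u'$ on each dyadic cube of side $2^{m-b}$. Then
\begin{equation}\label{eq:close}
\|\Pi_{b+m}u-u'\|_p+\|u'-\bar u\|_p\le Ct^{-\alpha}\|u\|_p .
\end{equation}
Moreover, for every admissible $F$ and every $\ell\in[2^{-b-1},2^{-b}]$,
\begin{equation}\label{eq:coarse}
\int_QF(x,u)\,dx\ge\int_QF_{z+\ell Q}(\bar u(z))\,dz-Ct^{-\alpha}\big(1+\|u\|_p^p\big).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:gap} to the intervals $(N_0+4(a-1)m,N_0+4am]$, $1\le a\le I$, and write the selected one as $(b-3m,b+m]$. This bounds the first term in \eqref{eq:close}. The second is bounded by Poincar\'e's inequality, since \eqref{eq:BJ} gives
\begin{equation}\label{eq:slow}
2^{m-b}\|\nabla u'\|_p\le C2^{-2m}\|u\|_p .
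\end{equation}
The spectrum of $u-\Pi_{b+m}u$ lies in $\{|k|\ge2^{m-2}/\ell\}$. Let $w_z\in\cD(Q)$ be given by Lemma~\ref{lem:cut} for this field, with $S=2^{m-2}$. By \eqref{eq:close} and \eqref{eq:slow},
\[
\|u(z+\ell y)-\bar u(z)-w_z(y)\|_{L^p(Q\times Q)}\le Ct^{-\alpha}\|u\|_p .
\]
Let $\tilde F$ be the periodic extension of the restriction of $F$ to $Q$. The left-hand side of \eqref{eq:coarse} equals $\int_Q\int_Q\tilde F(z+\ell y,u(z+\ell y))\,dy\,dz$, while
\[
\int_Q\tilde F(z+\ell y,\bar u(z)+w_z(y))\,dy\ge\tilde F_{z+\ell Q}(\bar u(z)).
\]
By \eqref{eq:pert}, this proves \eqref{eq:coarse} for $\tilde F$. Finally, $\tilde F_{z+\ell Q}=F_{z+\ell Q}$ whenever $z+\ell Q\subset Q$. The other points $z$ occupy at most a fraction $n2^{-m}$ of each dyadic cube of side $2^{m-b}$. Since $\bar u$ is constant on these cubes, such points contribute at most $C2^{-m}(1+\|u\|_p^p)$.
\end{proof}

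We need \eqref{eq:avg} for many cubes and mean fields at once. Let $P_0$ be a cube of side $L$, let $\rho\ge1$, and set
\begin{equation}\label{eq:Nt}
N:=\lfloor\log_2L\rfloor,\qquad t:=\lfloor N/5\rfloor .
\end{equation}
Assume that $t$ is large. We call $f$ \emph{good for} $(P_0,\rho)$ if
\begin{equation}\label{eq:good}
\Big|\fint_Pf_{z+2^jQ}(\eta)\,dz-g_j(\eta)\Big|\le Ct^{-1}\big(\jb\eta^p+\rho^p\big)
\end{equation}
for all $j\ge0$, all dyadic subcubes $P\subseteq P_0$ of side at least $2^{j+m}$, and all $|\eta|\le\rho L^{n+1}$. By Lemma~\ref{lem:avg}, $f$ is good in cases (a) and (b). In case (c), it suffices by (H2) to check \eqref{eq:good} for $\eta$ in a net of mesh $\rho/L$. This involves at most $L^C$ events, each failing with probability at most $C\exp(-2^{\gamma m})$. Hence, $f$ is good with probability at least $1-Ce^{-(\log L)^2}$.

\begin{proposition}\label{prop:sandwich}
With the notation in \eqref{eq:Nt} and $t$ large, assume that $f$ is good for $(P_0,\jb\xi)$. Then there is $v\in\cV_N$ with $\|v\|_p\le C\jb\xi$ such that
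\begin{equation}\label{eq:sandwich}
\int_Qg_t(\xi+v)\,dx-Ct^{-\alpha}\jb\xi^p\le f^\#_{P_0}(\xi)\le f_{P_0}(\xi)\le g_{4t}(\xi)+Ct^{-\alpha}\jb\xi^p .
\end{equation}
\end{proposition}

\begin{proof}
The last inequality follows from \eqref{eq:subadd} with $\ell=2^{4t}$ and \eqref{eq:good}. For the first one, write $P_0=x_0+LQ$ and $F(x,\cdot):=f(x_0+Lx,\cdot)$. Choose an $\cA$-free $u\in L^p_\#$ with mean $\xi$ and $\int_QF(x,u)\,dx\le f_{P_0}^\#(\xi)+t^{-1}$. Then $\|u\|_p\le C\jb\xi$. Apply Lemma~\ref{lem:coarse} with $N_0=N-t$, and take $j:=N-b\in[0,t]$ and $\ell:=2^j/L$. The cubes on which $\bar u$ is constant correspond to dyadic subcubes of $P_0$ of side at least $2^{j+m}$, and $|\bar u|\le CL^n\jb\xi\le L^{n+1}\jb\xi$. Using \eqref{eq:good} on each of them in \eqref{eq:coarse}, we get
\[
f^\#_{P_0}(\xi)\ge\int_Qg_j(\bar u)\,dz-Ct^{-\alpha}\jb\xi^p .
\]
Since $g_j\ge g_t$, \eqref{eq:close} yields the claim with $v:=u'-\xi$.
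\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\xi$. For large $t$, some realization is good for $(2^{5t}Q,\jb\xi)$. As the functions $g_j$ are deterministic, \eqref{eq:sandwich} gives condition (ii) of Proposition~\ref{prop:abstract}. Condition (i) is Lemma~\ref{lem:upper}. Therefore, $\fh$ is $\cA$-quasiconvex and
\begin{equation}\label{eq:rate}
0\le g_t-\fh\le Ct^{-\alpha}\jb\cdot^p\qquad\text{for all }t\ge1 .
\end{equation}
In particular, $\int_Qg_t(\xi+v)\,dx\ge\fh(\xi)$ in \eqref{eq:sandwich}. Thus, \eqref{eq:sandwich} and \eqref{eq:rate} imply \eqref{eq:main} for large $L$, whenever $f$ is good for $(P,\jb\xi)$. For bounded $L$, \eqref{eq:main} follows from (H1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Since the preceding estimates hold for arbitrary cubes, we may assume that $\overline\Omega\subset Q$. We may also assume that $\e$ is small. Let $L:=1/\e$, let $t$ be as in \eqref{eq:Nt}, and suppose that $f$ is good for $(LQ,\rho)$. Extend $v$ periodically, and let $b$, $v'$, and $\bar v$ be given by Lemma~\ref{lem:coarse} with $N_0=t$. Let $U$ be the union of the dyadic cubes $P$ of side $h:=2^{m-b}\in[2^{-2t},2^{-t}]$ contained in $\Omega$. Then $|\Omega\setminus U|\le C2^{-t}$. For each such $P$, let $\eta_P$ be the value of $u_0+\bar v$ at its center; note that $|\eta_P|\le\rho L^{n+1}$.

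\textit{Step~1.} Fix $x_0\in\Omega$, set $s:=2^{-b}$, and define, for $x\in Q$,
\[
v^-(x):=(\phi_s*v)\big(x_0+(1+C_0h)(x-x_0)\big).
\]
Since $\Omega$ is convex, for a large constant $C_0$ the support of $v^-$ lies in $\Omega$ at distance greater than $\sqrt n\,h$ from $\partial\Omega$. Thus, $v^-\in\cD(\Omega)$ and $v^-=0$ a.e.\ outside $U$. By \eqref{eq:BJ},
\[
\|\phi_s*(v-\Pi_{b+m}v)\|_p\le C2^{-b-m}\|\nabla\phi_s*v\|_p\le C2^{-m}.
\]
With \eqref{eq:close} and \eqref{eq:slow}, this gives $\|\phi_s*v-v'\|_p\le Ct^{-\alpha}$. The dilation changes $v'$ by at most $Ch\|\nabla v'\|_p$ in $L^p$. Hence,
\begin{equation}\label{eq:vminus}
\|v^--v'\|_p+\|v^--\bar v\|_p\le Ct^{-\alpha}.
\end{equation}
Any $\zeta\in W^{1,p'}(\Omega;\R^d)$ extends to a periodic function of comparable norm, and $\int_Q\zeta\cdot(v-v')=\int_Q(\zeta-\Pi_{b-3m}\zeta)\cdot v$. By \eqref{eq:BJ} and \eqref{eq:vminus}, $\|v^--v\|_*\le Ct^{-\alpha}$.

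\textit{Step~2.} We apply \eqref{eq:coarse} to the integrand equal to $f(x/\e,u_0(x)+\xi)$ for $x\in\Omega$ and to $|\xi|^p$ otherwise, choosing $\ell$ so that $L\ell=2^j$ with $j\in\N$. The left-hand side is $F_\e(u_0+v)$. On the right-hand side, we discard the nonnegative contribution of $Q\setminus U$ and freeze $u_0$ on each $P$. The points $z\in P$ with $z+\ell Q\not\subset P$ have relative volume at most $n2^{-m}$. Using \eqref{eq:good} and $g_j\ge\fh$, we obtain
\begin{equation}\label{eq:liminf}
F_\e(u_0+v)\ge\sum_{P\subset U}|P|\fint_{LP}f_{z+2^jQ}(\eta_P)\,dz-Ct^{-\alpha}\ge\sum_{P\subset U}|P|\fh(\eta_P)-Ct^{-\alpha}.
\end{equation}
By \eqref{eq:vminus}, the last sum is at least $F_{\rm hom}(u_0+v^-)-Ct^{-\alpha}$.

\textit{Step~3.} As $\fh$ is $\cA$-quasiconvex, it coincides with its own cell energies. The argument for \eqref{eq:liminf}, with $\fh$ in place of $f$, therefore gives
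\[
\sum_{P\subset U}|P|\fh(\eta_P)\le F_{\rm hom}(u_0+v)+Ct^{-\alpha}.
\]
The cubes $LP$ have side at least $2^{3t}$. By \eqref{eq:subadd} with $\ell=2^t$, \eqref{eq:good}, and \eqref{eq:rate}, there are $w_P\in\cD(P)$ such that
\[
\fint_Pf(x/\e,\eta_P+w_P)\,dx\le\fh(\eta_P)+Ct^{-\alpha}\jb{\eta_P}^p .
\]
Set $v^+:=v^-+\sum_Pw_P$. By (H1), $\|v^+\|_p\le C$. Each $w_P$ has zero mean, so $\|v^+-v^-\|_*\le Ch$ by Poincar\'e's inequality. The bound for $F_\e(u_0+v^+)$ follows from \eqref{eq:pert} and \eqref{eq:vminus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $t:=\lfloor\frac13\log_2(1/|R-R'|)\rfloor$ is large. By Kronecker's theorem, for each $z$ there is $z'$ such that $Rz'$ is within $2^{-t}$ of $R'z$ modulo $\Z^{\bar n}$. Then $|f'(z+x,\cdot)-f(z'+x,\cdot)|\le C2^{-\vartheta t}\jb\cdot^p$ for $x\in2^{2t}Q$. By Theorem~\ref{thm:main} for $f$,
\begin{equation}\label{eq:meso}
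|f'_{z+\ell Q}-\fh|\le Ct^{-\alpha}\jb\cdot^p\qquad\text{for all }z\in\R^n,\ \ell\in[2^t,2^{2t}].
\end{equation}
Together with \eqref{eq:subadd}, this gives the upper bound for $f'_{\rm hom}=\lim_Nf'_{2^NQ}$. For the lower bound, let $N\ge2t$, and let $u-\xi$ be an almost optimal competitor for $f'_{2^NQ}(\xi)$, rescaled to $Q$ and extended periodically. We apply Lemma~\ref{lem:coarse} with $N_0=N-2t$ and $\ell=2^{-b}$. Since $2^{N-b}\in[2^t,2^{2t}]$, \eqref{eq:meso} yields
\[
f'_{2^NQ}(\xi)\ge\int_Q\fh(u')\,dx-Ct^{-\alpha}\jb\xi^p\ge\fh(\xi)-Ct^{-\alpha}\jb\xi^p .
\]
We conclude by letting $N\to\infty$.
\end{proof}

\section{The curl case}\label{sec:curl}

\subsection{A medium with logarithmic error}

Here, we prove Theorem~\ref{thm:lower}. Let $\mathbf 1:=(1,1,1)$ and
\[
\cK:=\{s\mathbf 1+e_i:\ -1\le s\le0,\ i=1,2,3\}\cup\{-\mathbf 1\}\subset\R^3 .
\]
We build a medium in which the mean gradients $\diag g$, $g\in\cK$, cost no energy. The origin can be reached from these states by lamination, but only approximately and in many small steps, as for degenerate $T_N$-configurations (see \cite{KMS03}). The next lemma shows that a sample of size $L$ has room for only $O(\log L)$ steps. Its proof adapts the dyadic approach to separately convex functions in \cite{Mu99,LMM11}.

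For periodic functions on $\Z^3$, we denote by $E$ the mean over a period and by $\|\cdot\|$ the associated $L^2$ norm. We write $D_lU:=U(\cdot+e_l)-U$.

\begin{lemma}\label{lem:lattice}
Let $L\ge2$ be an integer, let $U:\Z^3\to\R^3$ be $L\Z^3$-periodic, and set $X:=(D_1U_1,D_2U_2,D_3U_3)$. Then
\[
\delta:=\|\dist(X,\cK)\|+\sum_{l\ne i}\|D_lU_i\|\ge c(\log L)^{-3}.
\]
\end{lemma}

\begin{proof}
We may assume that $\delta\le1$, so that $\|X\|\le C$. For $g\in\R^3$, let $\mu(g):=\min_ig_i$ and
\[
\Phi(g):=\sum_{i=1}^3\prod_{l\ne i}(g_l-g_i)_+ .
\]
Each summand is convex in each variable separately, $|D\Phi(g)|\le C|g|$, and $\Phi=0$ on $\cK$. If the coordinates of $g$ are $a\le a'\le a''$, then $\Phi(g)=(a'-a)(a''-a)$. Consequently,
\begin{equation}\label{eq:mid}
\min_{i\ne l}g_i\le\mu(g)+\Phi(g)^{1/2}\qquad\text{for }l=1,2,3 .
\end{equation}
On $\cK$, we have $4\mu(g)\le g_1+g_2+g_3-1$. Since $EX=0$, it follows that
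\begin{equation}\label{eq:start}
E\mu(X)\le-\tfrac14+C\delta,\qquad E\Phi(X)\le C\delta .
\end{equation}

Set $X^0:=X$. For $\nu=3j+l-1$, with $j\ge0$ and $l\in\{1,2,3\}$, define
\[
Y^\nu:=X^\nu(\cdot+2^je_l),\qquad X^{\nu+1}:=\tfrac12(X^\nu+Y^\nu).
\]
Then $X^\nu$ is the moving average of $X$ over a box with sides $2^j$ or $2^{j+1}$. In particular, $\|X^\nu\|\le C$, and $X_i^\nu$ is an average of translates of $s^{-1}(U_i(\cdot+se_i)-U_i)$ for some $s\ge2^j$. This has two consequences. First,
\begin{equation}\label{eq:transv}
\|Y_i^\nu-X_i^\nu\|\le2\|D_lU_i\|\le2\delta\qquad\text{for }i\ne l .
\end{equation}
Second, by periodicity, $\|X^{3N}\|\le C2^{-N}L$. We fix $1\le N\le C\log L$ such that $\|X^{3N}\|\le\frac18$.

Let $Z$ be obtained from $X^\nu$ by replacing its $l$-th coordinate with $Y^\nu_l$. By \eqref{eq:transv}, $\|Z-Y^\nu\|\le C\delta$. Separate convexity and $E\Phi(Y^\nu)=E\Phi(X^\nu)$ give
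\[
E\Phi(X^{\nu+1})\le\tfrac12E\Phi(X^\nu)+\tfrac12E\Phi(Z)+C\delta\le E\Phi(X^\nu)+C\delta .
\]
Hence, $E\Phi(X^\nu)\le CN\delta$ for $\nu\le3N$. By \eqref{eq:transv} and \eqref{eq:mid},
\[
E\mu(X^{\nu+1})\le E\min_{i\ne l}X_i^\nu+C\delta\le E\mu(X^\nu)+C(N\delta)^{1/2}.
\]
Summing in $\nu$ and using \eqref{eq:start}, we get $-\frac18\le E\mu(X^{3N})\le-\frac14+CN^{3/2}\delta^{1/2}$. Thus, $\delta\ge cN^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We construct a medium of period $20$; a change of scale then gives period one. Each cell contains a rigid core, whose infinitesimal rotation is required to lie in $\cK$. A system of linear constraints converts this rotation into a stretch of the cell.

\textit{Step~1. The integrand.} Choose nonnegative functions $a\in C_c^\infty(-1,1)$, $\chi\in C_c^\infty(-2,2)$, and $\tilde\chi\in C_c^\infty(-2,7)$ with $\int a=1$, $\chi=1$ on $[-1,1]$, and $\tilde\chi=1$ on $[-1,6]$. Extend them with period $20$. The set $\cK$ is a disjoint union of four compact convex sets, so $\dist^2(\cdot,\cK)$ is $C^{1,1}$ near $\cK$. Hence, there is $W:\R^3\to\R$ with Lipschitz gradient such that $c\dist^2(\cdot,\cK)\le W\le C\dist^2(\cdot,\cK)$.

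For $\xi\in\R^{3\times3}$, let $\xi^{\rm s}$ and $\xi^{\rm a}$ be its symmetric and antisymmetric parts, and define $r(\xi)\in\R^3$ by $\xi^{\rm a}x=r(\xi)\times x$. We use the convention $(\nabla\varphi)_{il}=\partial_l\varphi_i$. Below, $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$. For a large constant $\lambda$, set
\begin{align*}
f(x,\xi):={}&\sum_{(i,j,k)}\Big[\chi(x_i+8)\big(\xi_{ij}^2+\xi_{ik}^2\big)+\chi(x_j-5)\chi(x_k)\big(\xi_{ii}+20a(x_i)\xi_{jk}\big)^2+\tilde\chi(x_i)\chi(x_j)\chi(x_k)\xi_{ii}^2\Big]\\
&+\chi(x_1)\chi(x_2)\chi(x_3)\big(\lambda|\xi^{\rm s}|^2+W(r(\xi))\big)+(|\xi|-\lambda)_+^2 .
\end{align*}
This function satisfies (H1)--(H2) with $p=2$ and has the stated regularity. Moreover,
\[
\lambda|\xi^{\rm s}|^2+W(r(\xi))=\big(2\lambda|r(\xi)|^2+W(r(\xi))\big)+\lambda(\tr\xi)^2-2\lambda\tr\operatorname{cof}\xi,
\]
and the first term on the right-hand side is convex for large $\lambda$. Thus, $f(x,\cdot)$ is polyconvex.

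\textit{Step~2. We show that $\fh(0)=0$.} Let $\Psi(s):=20\int_0^sa$, so that $\Psi(s)-s$ is periodic. Let $\zeta_i$ be a smooth function equal to $1$ on $\{-2\le x_i\le7,\ |x_j|,|x_k|\le2\}$ and supported in $\{-3<x_i<8,\ |x_j|,|x_k|<3\}$. For $g\in\cK$, define
\[
\varphi_i(x):=g_i\Psi(x_i)+\zeta_i(x)\big((g\times x)_i-g_i\Psi(x_i)\big),
\]
where the second summand is extended periodically from $(-10,10)^3$. Then $\nabla\varphi$ is periodic with mean $\diag g$. We take $\lambda$ so large that $|\nabla\varphi|\le\lambda$ for all $g\in\cK$.

We check that $f(x,\nabla\varphi)=0$ in $(-10,10)^3$. On the supports of the first two weights in the square bracket, $\varphi_i=g_i\Psi(x_i)$. Where the second weight and $a(x_i)$ are both nonzero, $\zeta_j=1$, and so $\partial_k\varphi_j=\partial_k(g\times x)_j=-g_i$. Hence, the first two terms vanish. On the support of the third weight, $\varphi_i=(g\times x)_i$, which does not depend on $x_i$. Finally, $\varphi=g\times x$ on $(-2,2)^3$.

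By Theorem~\ref{thm:main}, the function $h(g):=\fh(\diag g)\ge0$ therefore vanishes on $\cK$. It is locally Lipschitz, and it is separately convex because $\fh$ is rank-one convex. Given $N\in\N$, let $p_0:=0$ and $p_{\nu+1}:=p_\nu-e_l/N$, where $l\equiv\nu+1$ modulo $3$. Then $p_{3N}=-\mathbf 1$ and, for $\nu<3N$,
\[
p_\nu=\tfrac N{N+1}\,p_{\nu+1}+\tfrac1{N+1}(p_\nu+e_l),\qquad\dist(p_\nu+e_l,\cK)\le2/N .
\]
Thus, $h(p_\nu)\le\max\{h(p_{\nu+1}),C/N\}$. It follows that $h(0)\le C/N$ for every $N$, and so $\fh(0)=0$.

\textit{Step~3. The lower bound.} Let $\varphi\in W^{1,2}_{\rm loc}(\R^3;\R^3)$ be $20L\Z^3$-periodic. For $z\in\Z^3$, let $\e_z^2$ be the integral of $f(x,\nabla\varphi)$ over $20z+(-40,40)^3$. By Korn's inequality, there is $g^z\in\R^3$ such that $\nabla\varphi$ is within $C\e_z$ of $\nabla(g^z\times x)$ in $L^2(20z+(-1,1)^3)$. The term containing $W$ then gives $\dist(g^z,\cK)\le C\e_z$. Let $\theta(x):=a(x_1)a(x_2)a(x_3)$ on $(-1,1)^3$ and $\theta:=0$ elsewhere, and define
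\[
U_i(z):=\frac1{20}\int\theta(x)\,\varphi_i(20z-8e_i+5e_j+x)\,dx .
\]
We compute $D_lU_i(z)$ by integrating $\partial_l\varphi_i$ along segments of length $20$. If $l\ne i$, these segments lie where the first weight equals $1$, so $|D_lU_i(z)|\le C\e_z$. If $l=i$, they lie where the second weight equals $1$, and they cross exactly one bump of $a$. Therefore,
\begin{align*}
D_iU_i(z)&=-\int\theta(x)\,\partial_k\varphi_j(20z+5e_j+x)\,dx+O(\e_z)\\
&=\int\partial_k\theta(x)\,\varphi_j(20z+5e_j+x)\,dx+O(\e_z).
\end{align*}
The third term in the square bracket, with $j$ in place of $i$, controls $\partial_j\varphi_j$ between $20z+x$ and $20z+5e_j+x$. We may thus delete the shift $5e_j$ at a cost $O(\e_z)$. Integrating by parts once more, we find $D_iU_i(z)=g_i^z+O(\e_z)$. By Lemma~\ref{lem:lattice},
\[
c(\log L)^{-6}\le E\,\e_z^2\le C\fint_{20LQ}f(x,\nabla\varphi)\,dx .
\]
This proves the claim for $f$. After rescaling, multiplication by $2+\cos(2\pi\sqrt2\,x_1)$ changes all cell energies by a factor between $1$ and $3$, and the product satisfies (a) with $Rx=(x,\sqrt2\,x_1)$.
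\end{proof}

\subsection{The local character of the $G$-closure}

We use the following standard facts about functionals $\int f^k(x,\nabla\varphi)\,dx$ under (H1); see \cite{BrDe98}. A subsequence $\Gamma$-converges, on all bounded open sets simultaneously, to an integral functional. The limit integrand is quasiconvex and satisfies (H1), and hence it is admissible. Finally, $\Gamma$-convergence on a cube implies the convergence of the Dirichlet cell energies on that cube.

\begin{proposition}\label{prop:cont}
Let $\cA={\rm curl}$, and let $h^k$ and $h$ be $Q$-periodic integrands satisfying (H1)--(H2) with the same constant. If the functionals associated with $h^k$ $\Gamma$-converge on $Q$ to the one associated with $h$, then $h^k_{\rm hom}\to h_{\rm hom}$ pointwise.
\end{proposition}

\begin{proof}
Fix an integer $L\ge2$. Every subsequential $\Gamma$-limit on the open subsets of $LQ$ is an integral functional that agrees with the functional of $h$ on each unit cell, and hence on $LQ$. Thus, $h^k_{LQ}(\xi)\to h_{LQ}(\xi)$. All $Q$-periodic media satisfy (b) with the constant $\sqrt n$, so Theorem~\ref{thm:main} applies uniformly in $k$ and gives
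\[
\limsup_{k\to\infty}|h^k_{\rm hom}(\xi)-h_{\rm hom}(\xi)|\le C\jb\xi^p(\log L)^{-\alpha}.
\]
We let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Let $h^\rho$ be the periodic extension of $(y,\xi)\in Q\times\R^d\mapsto f^\infty(x+\rho y,\xi)$. Homogenized integrands are unchanged by translations and dilations of the medium. By Proposition~\ref{prop:cont}, $(f^{k,x,\rho})_{\rm hom}\to h^\rho_{\rm hom}$ as $k\to\infty$.

For a.e.\ $x$, the function $f^\infty(x,\cdot)$ is quasiconvex and, by Lebesgue's differentiation theorem and (H2), $h^\rho\to f^\infty(x,\cdot)$ in $L^1(Q;C(\overline{B_s}))$ for every $s>0$. By the decomposition lemma \cite{FMP98}, a bounded sequence of gradients in $L^p$ has a subsequence that agrees, outside sets of vanishing measure, with a $p$-equiintegrable sequence of gradients. As the integrands are nonnegative, it suffices to test the $\Gamma$-liminf inequality on such sequences. Along them, the energies of $h^\rho$ and $f^\infty(x,\cdot)$ differ by $o(1)$, so the inequality follows from quasiconvexity. Constant sequences are recovery sequences. Hence, the functionals of $h^\rho$ $\Gamma$-converge on $Q$ to that of $f^\infty(x,\cdot)$. A quasiconvex function is its own homogenized integrand, and Proposition~\ref{prop:cont} yields $h^\rho_{\rm hom}\to f^\infty(x,\cdot)$ as $\rho\to0^+$.
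\end{proof}

\end{document}
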